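\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\codim}{codim}

\title[Prime tuples over a fixed finite field]{Prime tuples over a fixed finite field: uniform bounds and exact asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hardy--Littlewood conjecture, twin primes, Chowla conjecture, function fields, nearby cycles}
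\subjclass[2020]{Primary 11T55; Secondary 11N05, 14F20}

\begin{document}
\begin{abstract}
Let $h_1,\ldots,h_k\in\F_q[T]$ be distinct and of degree less than $n$. For every $k\geqslant2$ and every fixed prime power $q\geqslant5^{432k^3}$, we prove the Hardy--Littlewood asymptotic formula for the number of monic $f$ of degree $n$ such that all $f+h_j$ are irreducible. The error term saves a power of $q^n$, uniformly in the shifts. We prove Chowla's conjecture for $k$ shifts under the same hypothesis. There is no condition on the characteristic, so the twin prime asymptotic follows over every large prime field. The proof expresses clusters of roots through polynomial remainders, divides them out, and deduces that the top cohomology of a variety of roots contains only small representations of the symmetric groups.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Write $\mathcal M_n$ for the set of monic polynomials of degree $n$ in $\F_q[T]$, and put $|f|=q^{\deg f}$. Let $\Lambda$ and $\mu$ be the von Mangoldt and M\"obius functions of $\F_q[T]$. Given distinct polynomials $h_1,\ldots,h_k$, let $\nu(P)$ be the number of classes they occupy modulo a monic irreducible $P$, and put
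\[
 \mathfrak S:=\prod_P\Bigl(1-\frac{\nu(P)}{|P|}\Bigr)\Bigl(1-\frac1{|P|}\Bigr)^{-k}.
\]
The Hardy--Littlewood conjecture for $\F_q[T]$ predicts that $\prod_j\Lambda(f+h_j)$ has mean value $\mathfrak S$ on $\mathcal M_n$ as $n\to\infty$ with $q$ fixed. Chowla's conjecture predicts that $\prod_j\mu(f+h_j)$ has mean value zero. We prove both once $q$ exceeds a bound depending only on $k$.

\begin{theorem}[Uniform bounds and exact asymptotics]\label{thm:main}
Let $k\geqslant2$, let $q\geqslant5^{432k^3}$ be a prime power, and let $h_1,\ldots,h_k\in\F_q[T]$ be distinct and of degree less than $n$.
\begin{enumerate}[label=(\arabic*),ref=\arabic*,leftmargin=2.2em]
\item\label{it:primes}\emph{Prime tuples.} We have
\[
 \sum_{f\in\mathcal M_n}\prod_{j=1}^k\Lambda(f+h_j)=\mathfrak S\,q^n+O\bigl(q^{n-n/(50k^2)}\bigr).
\]
The number of $f\in\mathcal M_n$ with every $f+h_j$ irreducible is $\mathfrak S\,q^n/n^k$, up to an error of the same size.
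\item\label{it:chowla}\emph{M\"obius correlations.} We have
\[
 \Bigl|\sum_{f\in\mathcal M_n}\prod_{j=1}^k\mu(f+h_j)\Bigr|\leqslant3q^{1/2}\,q^{n-n/(48k^2)}.
\]
\end{enumerate}
The implied constants depend only on $k$ and $q$.
\end{theorem}

When $n$ is fixed and $q\to\infty$, the corresponding statements are due to Pollack~\cite{Pollack}, Bary-Soroker~\cite{BS}, Carmon--Rudnick~\cite{CR} and Carmon~\cite{Carmon}, with refinements by Gorodetsky--Sawin~\cite{GS}. Their error terms give no asymptotic for fixed $q$. For fixed $q$, Hall~\cite{Hall} found infinitely many twin primes with constant difference in a thin family, and Castillo, Hall, Lemke Oliver, Pollack and Thompson~\cite{CHLPT} transferred the Maynard--Tao sieve. Klurman, Mangerel and Ter\"av\"ainen~\cite{KMT} proved the logarithmically averaged two-point Chowla conjecture.

The closest earlier work is that of Sawin and Shusterman~\cite{SS}. For $q$ a power of an odd prime $p$, they prove the twin prime asymptotic when $q>685090p^2$, and Chowla's conjecture for $k$ shifts when $q>p^2k^2e^2$. They use the fact that $\mu$ imitates a Dirichlet character on polynomials with a fixed derivative, and this forces $q$ to be much larger than $p$. Their thresholds are far smaller than ours where they apply. Theorem~\ref{thm:main} removes the dependence on $p$ and the restriction to pairs of primes. To our knowledge, the asymptotic in part~(\ref{it:primes}) was not known over any fixed field for $k\geqslant3$, nor over any prime field or field of characteristic two for $k=2$.

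One ingredient of the proof resembles a device that Fan~\cite[Proposition~2.2 and Lemma~4.1]{Fan} uses to study deep holes of Reed--Solomon codes. A condition on a set of points is written in terms of a remainder modulo its root polynomial. A chosen subset is then divided out, leaving a smaller problem of the same shape. Here the points are the roots of the $f+h_j$. The remainder shows that a cluster of nearby roots depends on all the other roots only through one residue class of small modulus. Dividing out the cluster leads to the same problem in an arithmetic progression.

The other ingredient is homological stability, whose use in arithmetic statistics goes back to Ellenberg--Venkatesh--Westerland~\cite{EVW} and Church--Ellenberg--Farb~\cite{CEF}. The passage to a variety of ordered roots and its vanishing cycles follows Sawin~\cite{Sawin}. Our induction is a sheaf-theoretic counterpart of the cell arguments of Galatius--Kupers--Randal-Williams~\cite{GKRW}. It is guided by the dictionary of Kapranov--Schechtman~\cite{KS} between algebras and perverse sheaves on symmetric powers. We use these ideas, but no theorem from these papers.

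Section~\ref{sec:criterion} states the cohomological theorem and converts it into a bound for divisor sums. Section~\ref{sec:clusters} treats remainders and division. Section~\ref{sec:base} handles the degenerate case in which all shifts coincide, and Section~\ref{sec:induction} reduces to that case. Section~\ref{sec:proof} completes the proof, and Section~\ref{sec:conclusion} records consequences and limitations.

\section{A counting criterion from root sets}\label{sec:criterion}

\subsection{Conventions}
Varieties are over $\overline\F_q$. Sheaves have coefficients in $\E=\overline{\mathbb Q}_\ell$, where $\ell\nmid q$. Functors are derived and Tate twists are omitted. On an equidimensional variety $Z$, we call $\cK$ \emph{perverse} if $\cK[\dim Z]$ is perverse in the usual sense. We use the following standard facts.
\begin{enumerate}[label=(F\arabic*),ref=F\arabic*,leftmargin=2.6em]
\item\label{F1} On a local complete intersection $Z$, the constant sheaf and the shifted dualizing complex $\omega_Z[-2\dim Z]$ are perverse. Smooth pullback, external product, and direct image along an affine open immersion are exact on perverse sheaves. If $\cK$ is perverse and $W$ is closed, then $H^d_W(Z,\cK)=0$ for $d<\codim W$. If $S$ is smooth and locally closed and $i_S^!\cK$ has lisse cohomology, then $i_y^!\cK$ lies in degrees at least $\codim S+2\dim S$ for $y\in S$. See \cite{BBD} and \cite[Chapter~III]{KW}.
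\item\label{F2} For varieties over $\A^1$ with coordinate $\lambda$, the nearby cycles $R\Psi$ at $\lambda=0$ preserve perversity. They commute with smooth pullback and with external products on fibre products over $\A^1$. On a flat local complete intersection, $\E\to R\Psi(\E)$ is a monomorphism of perverse sheaves, since its cone is perverse. See \cite[Section~4]{Illusie}.
\item\label{F3} If a subvariety of $\A^u$ is defined by $v$ equations of degree at most $\delta$, its compactly supported Betti numbers sum to at most $3(\delta+2)^{u+v}$ \cite[Theorem~12]{Katz}.
\end{enumerate}

Put $\Gamma_n=(S_n)^k$. A representation of $\Gamma_n$ has \emph{width at most $r$} if each irreducible constituent has a nonzero vector fixed by $\Gamma_{n-r}$. This is no condition when $r\geqslant n$. The property passes to duals, subquotients and extensions. If a representation of $\Gamma_{n-s}\times\Gamma_s$ has width at most $r$ over $\Gamma_{n-s}$, its induction to $\Gamma_n$ has width at most $r+s$.

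\subsection{The variety of roots}
Let $Y$ be the variety of pairs $(x,f)$, where $x=(x_{ji})$ is a $k\times n$ array, $f$ is monic of degree $n$, and
\[
 \prod_{i=1}^n(T-x_{ji})=f+h_j\qquad(1\leqslant j\leqslant k).
\]
It has dimension $n$, and $\Gamma_n$ permutes the entries within each row. The following theorem holds over every finite field and is proved in Section~\ref{sec:proof}.

\begin{theorem}[Width of the top cohomology]\label{thm:width}
If $d\geqslant0$ and $n\geqslant(21k+3)(d+1)$, then $H_c^{2n-d}(Y,\E)$ has width at most $(4k+2)d$.
\end{theorem}

For $\mathbf i=(i_1,\ldots,i_k)$ with $1\leqslant i_j\leqslant n$, put
\[
 S(\mathbf i):=\sum_{f\in\mathcal M_n}\ \prod_{j=1}^k\ \sum_{\substack{a\in\mathcal M_{i_j}\\ a\mid f+h_j}}\mu(a).
\]

\begin{proposition}[Long divisor sums]\label{prop:long}
Assume Theorem~\ref{thm:width}. If $\max_j i_j>n/k$, then
\[
 |S(\mathbf i)|\leqslant3\cdot5^{9kn}\,q^{n+1/2-n/(24k^2)}.
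\]
\end{proposition}
\begin{proof}
Consider tuples of monic $a_j,b_j$ of degrees $i_j,n-i_j$ such that $a_jb_j-h_j$ is independent of $j$. Let $V$ be the locus where every $a_j$ is squarefree. Let $\cL$ be the product of the sign local systems attached to the roots of the $a_j$. Its trace function is $(-1)^{i_1+\cdots+i_k}\prod_j\mu(a_j)$. Thus $\pm S(\mathbf i)$ is the alternating trace of Frobenius on $H_c^*(V,\cL)$.

The variety $Y$ maps finitely onto the space of all such tuples, and the fibres are the orbits of $\prod_j(S_{i_j}\times S_{n-i_j})$. Take the part of the direct image on which each $S_{i_j}$ acts by the sign and each $S_{n-i_j}$ acts trivially. This is the extension of $\cL$ by zero, since a repeated root of $a_j$ puts a transposition in the stabilizer. Hence $H_c^*(V,\cL)$ is the corresponding isotypic part of $H_c^*(Y,\E)$.

An irreducible representation of $S_n$ with an $S_{n-r}$-fixed vector has at most $r+1$ rows. It therefore contains no sign representation of $S_i$ for $i>r+1$. If $d+1\leqslant n/(12k^2)$, then Theorem~\ref{thm:width} applies and $(4k+2)d+1\leqslant n/k$. So $H_c^{2n-d}(V,\cL)=0$ for these $d$. By Deligne's theorem~\cite{Deligne}, all remaining Frobenius eigenvalues have absolute value at most $q^{n+1/2-n/(24k^2)}$.

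To bound their number, adjoin polynomials $u_j,v_j,t_j$ satisfying
\[
 u_ja_j'v_j=1+a_jt_j,\qquad \deg u_j,\deg v_j<i_j,\qquad\deg t_j<2i_j-2.
\]
These equations force $a_j$ to be squarefree. The resulting variety $\widetilde V$ has at most $5kn$ variables and $4kn$ equations of degree at most three. It is a torus $\pi\colon\widetilde V\to V$ of relative dimension $m=\sum_j i_j$, whose fibre is the product of the groups of units modulo the $a_j$. We have $R^m\pi_!\E\cong\cL$. The $\ell$th power map acts on $R^{m+e}\pi_!\E$ by $\ell^e$, so the Leray spectral sequence degenerates. Thus (\ref{F3}) gives $\dim H_c^*(V,\cL)\leqslant3\cdot5^{9kn}$.
\end{proof}

\section{Remainders and clusters of roots}\label{sec:clusters}

\subsection{Families and their models}
We need a class of problems that is closed under division. A \emph{family} of degree $n$ consists of:
\begin{itemize}[leftmargin=2em]
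\item a nonempty open set $U$ in the line with coordinate $T$;
\item a monic polynomial $M$ of degree $N\leqslant n$ with no zero in $U$, and an invertible class $f_0$ modulo $M$;
\item regular functions $w_1,\ldots,w_k$ on $U\times\A^1$ that vanish at $\lambda=0$.
\end{itemize}
Let $H$ be the smooth variety of monic $f$ of degree $n$, with all roots in $U$ and $f\equiv f_0\pmod M$. For $I\subseteq[k]\times[n]$, put $P_{j,I}=\prod_{(j,i)\in I}(T-x_{ji})$ and
\[
 X_I:=\{(x_I,f,\lambda)\in U^I\times H\times\A^1:\ f+w_j\equiv0\ (\mathrm{mod}\ P_{j,I})\text{ for all }j\}.
\]
We omit the index $I$ when it is the whole set. The fibre $Z$ of $X$ at $\lambda=0$ is given by $P_1=\cdots=P_k=f$. Ordering the roots of a monic polynomial is a finite flat local complete intersection morphism. Hence $Z$ is a local complete intersection of dimension $n-N$.

A \emph{cluster} of $x\in Z$ is a maximal set of indices at which the coordinates of $x$ agree. A union of clusters has equally many indices in each row, and we call this number its \emph{size}. A cluster is \emph{simple} if it has size one, and \emph{multiple} otherwise. Let $Z_I\subseteq Z$ be the principal open set on which $I$ is a union of clusters. It is unchanged when $I$ is replaced by its complement.

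Let $\cN^I$ be the pullback to $Z_I$ of the nearby cycles of $\E$ on $X_I$. Thus $\cN^\varnothing=\E$, and $\cN$ is the complex of nearby cycles of $X$. Forgetting roots gives compatible maps $\cN^I\to\cN^{I'}$ on $Z_I\cap Z_{I'}$ for $I\subseteq I'$. Choosing a simple root is \'etale, so
\begin{equation}\label{eq:simple}
 \cN^I\xrightarrow{\ \sim\ }\cN^{I\cup\pi}\quad\text{wherever $\pi$ is a simple cluster.}
\end{equation}
Finally, let $Z(a)\subseteq Z$ be the open set on which $f$ has at least $n-a$ simple roots.

\begin{lemma}[Few multiple roots]\label{lem:codim}
If $3b\leqslant a+3$ and $2b\leqslant n-N$, then $Z\setminus Z(a)$ has codimension at least $b$.
\end{lemma}
\begin{proof}
Outside $Z(a)$, the multiple roots of $f$ have total multiplicity at least $a+1$. So $B^2\mid f$ for some monic $B$ of degree $b$ prime to $M$. Each $B$ imposes $2b$ independent conditions on $H$, and $B$ has $b$ parameters.
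\end{proof}

Let $J$ have $s$ indices in each row. Its \emph{model} is obtained by the same construction, with $H$ replaced by the space of pairs $(F,V)$ and with $f$ replaced by $FV$. Here $F$ is monic of degree $s$ with roots in $U$, $\deg V<ks$, and $\gcd(F,V)=1$. The marked roots are required not to be zeros of $V$. We obtain varieties $\wh X_{J'}$ for $J'\subseteq J$, and complexes $\wh\cN^{J'}$ on open subsets of the special fibre
\[
 \wh Z=\{(x_J,V):\ P_{1,J}=\cdots=P_{k,J}=F\}.
\]
This fibre is a local complete intersection of dimension $(k+1)s$. Near it, $\wh X=\wh X_J$ is a flat local complete intersection over $\A^1$. For $s=0$, $\wh Z$ is a point. Define
\[
 \rho\colon Z_J\to\wh Z,\qquad \rho(x)=\bigl(x_J,\ (f/F)\bmod F^k\bigr),\qquad F=P_{1,J}.
\]

\subsection{The remainder criterion and division}

\begin{lemma}[Remainder criterion]\label{lem:remainder}
Let $J_1,J_2$ be disjoint unions of clusters of $x\in Z$, of sizes $s_1,s_2$, that together contain all multiple clusters. Suppose that $n\geqslant N+(k+1)(s_1+s_2)$. Then, near $x$, the variety $X$ is smooth over $\wh X_1\times_{\A^1}\wh X_2$, and $(\rho_1,\rho_2)\colon Z\to\wh Z_1\times\wh Z_2$ is smooth. Moreover, pullback and cup product give isomorphisms
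\[
 \rho_1^*\wh\cN^{I\cap J_1}\otimes\rho_2^*\wh\cN^{I\cap J_2}\xrightarrow{\ \sim\ }\cN^I
\]
on $Z_I$ near $x$, compatibly with inclusions of the sets $I$.
\end{lemma}
\begin{proof}
Apply Hensel's lemma on an \'etale neighbourhood of $(f,0)$ in $H\times\A^1$. For $\nu=1,2$, the factor of $f$ with roots $x_{J_\nu}$ lifts uniquely to monic factors $F_\nu$ of $f$ and $Q_{\nu,j}$ of $f+w_j$. Let $V_\nu$ be the remainder of $f/F_\nu$ modulo $Q_{\nu,1}\cdots Q_{\nu,k}$. Then
\[
 F_\nu V_\nu+w_j\equiv f+w_j\equiv0\pmod{Q_{\nu,j}}.
\]
So $Q_{\nu,j}$ is also the corresponding factor in the model. Hence $X_I$ is locally obtained from $\wh X_{I\cap J_1}\times_{\A^1}\wh X_{I\cap J_2}$ by the base change
\[
 (f,\lambda)\longmapsto(F_1,V_1,F_2,V_2,\lambda),
\]
followed by the \'etale choice of some simple roots.

Both sides of this map are smooth over $\A^1$, so its smoothness can be checked at $\lambda=0$. There $f=F_1F_2R$. For fixed $F_1,F_2$, prescribing $V_1,V_2$ and requiring $f\equiv f_0\pmod M$ amounts to prescribing $R$ modulo $MF_1^kF_2^k$. This modulus has degree $N+k(s_1+s_2)\leqslant\deg R$. The conditions on $R$ are therefore independent and linear, which proves smoothness. The isomorphisms follow from (\ref{F2}).
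\end{proof}

The \'etale scheme parametrizing the factors $F_1,Q_{1,j}$ receives a canonical map from all of $Z_{J_1}$. So the maps $\rho_1^*\wh\cN^{J'}\to\cN^{J'}$, for $J'\subseteq J_1$, are defined globally on $Z_{J_1}\cap Z_{J'}$.

If $n\geqslant N+(k+1)a$, every $\cN^I$ is perverse on $Z_I\cap Z(a)$. To see this, let $J_1$ and $J_2$ consist of the multiple clusters inside and outside $I$, and use (\ref{F1}) and (\ref{F2}). The proof of the lemma also applies to a model and a partition $J=J_1\sqcup J_2$, because $V$ has $ks$ free coefficients. Hence every $\wh\cN^{J'}$ is perverse.

\begin{lemma}[Division by a cluster polynomial]\label{lem:division}
Suppose that $n\geqslant N+(k+1)a$. Let $J$ have size $s$ with $1\leqslant s\leqslant a$, and let $I$ be its complement. Let $\Omega\subseteq Z_J$ be the open set on which $f/F$ has at least $n-a$ simple roots. Let $\cP$ be perverse on $\wh Z$, and let $W\subseteq\wh Z$ be closed of codimension at least $c$. Then every irreducible $\Gamma_{n-s}$-constituent of
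\[
 H^D_{\rho^{-1}W}\bigl(\Omega,\ \rho^*\cP\otimes\cN^I\bigr)
\]
occurs in $H^{d'}(Z'(a-s),\cN')$ for some $d'\leqslant D-c$ and some family with $n'=n-s$ and $N'=N+ks$.
\end{lemma}
\begin{proof}
Fix $y=(x_J,V)\in\wh Z$. On $\rho^{-1}(y)$ we have $f=Ff_1$, where $f_1\equiv f_0/F\pmod M$ and $f_1\equiv V\pmod{F^k}$. Away from the roots of $F$,
\[
 f+w_j=F\,(f_1+w_j/F).
\]
So $\Omega\cap\rho^{-1}(y)=Z'(a-s)$ for the family with $U'=U\setminus\{F=0\}$, $M'=MF^k$ and $w_j'=w_j/F$.

At a point of $\Omega$, apply Lemma~\ref{lem:remainder} with $J_1=J$ and with $J_2$ the union of the multiple clusters in $I$. Here $s_1+s_2\leqslant a$. The same count of conditions on $R$ shows that $X'$, like $X_I$, is smooth over $\wh X_2$. Hence $\cN^I$ restricts to $\cN'$ on the fibre. Also, $\rho^*\cP\otimes\cN^I$ is locally the smooth pullback of $\cP\boxtimes\wh\cN^{J_2}$. Therefore the natural map from $(i_y^!\cP)\otimes\cN'$ to its $!$-restriction to the fibre is an isomorphism. Put $\cK=\rho_*(\rho^*\cP\otimes\cN^I)$, the direct image being taken from $\Omega$. Base change gives
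\begin{equation}\label{eq:fibre}
 i_y^!\cK\cong i_y^!\cP\otimes R\Gamma(Z'(a-s),\cN').
\end{equation}
This is equivariant for $\Gamma_{n-s}$, which acts trivially on the first factor.

Stratify $W$ by smooth connected varieties $S$ on which $i_S^!\cK$ and $i_S^!\cP$ have lisse cohomology. A constituent of $H^D_W(\wh Z,\cK)$ occurs in a stalk of some $\mathcal H^b(i_S^!\cK)$ with $b\leqslant D$. By purity, this stalk at $y$ is $H^{b+2\dim S}(i_y^!\cK)$. By (\ref{F1}), $i_y^!\cP$ lies in degrees at least $c+2\dim S$. The claim now follows from \eqref{eq:fibre}.
\end{proof}

\section{Coincident roots in a residue class}\label{sec:base}

In this section the coefficients are constant or of rank one, and the $w_j$ play no role. Write $Z_n(U)$ for $Z$ when $M=1$.

\begin{lemma}[No congruence condition]\label{lem:free}
Let $\cL$ be a lisse sheaf of rank one on $\operatorname{Sym}^nU$ whose pullback to $U^n$ is $\chi^{\boxtimes n}$. If $d<n/2$, then $H^d(Z_n(U),\cL)$ has width at most $d$.
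\end{lemma}
\begin{proof}
Translation shows that $Z_s(\A^1)$ is the product of $\A^1$ with a local complete intersection of dimension $s-1$. By (\ref{F1}), the $!$-restriction of $\E$ to its small diagonal is constant and lies in degrees at least $s-1$. At a point of that diagonal, the $!$-restriction lies in degrees at least $s+1$.

First suppose that $\chi$ is trivial. Then $\cL$ is trivial, because $S_n$ has fixed points on $U^n$. We prove the bound for all $d$, by induction on $d$ and on the number of points missing from $U$. The variety $Z_n(\A^1)$ is a cone, so it has the cohomology of a point. Let $z\notin U$. The complement of $Z_n(U)$ in $Z_n(U\cup\{z\})$ is stratified by the set of indices, of size $s\geqslant1$, whose coordinate is $z$. Near such a stratum, the larger variety is open in $Z_s(\A^1)\times Z_{n-s}(U)$. By the sequence for cohomology with supports, each constituent of $H^d(Z_n(U),\E)$ either occurs in $H^d(Z_n(U\cup\{z\}),\E)$, or is induced from $H^{d'}(Z_{n-s}(U),\E)$ with $d'\leqslant(d+1)-(s+1)$. In both cases its width is at most $d$.

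Now suppose that $\chi$ is nontrivial. We show that the group vanishes. Stratify $Z_n(U)$ by the partition into clusters. A stratum with $r$ clusters of sizes $m_1,\ldots,m_r$ is the ordered configuration space $\operatorname{Conf}_r(U)$. The $!$-restriction of $\cL$ to it is $\boxtimes_i\chi^{m_i}$ tensored with a constant complex in degrees at least $n-r$. Let $r_1$ be the number of simple clusters.

For $\jmath\colon\operatorname{Conf}_r(U)\to U^r$, the sheaf $R^b\jmath_*\E$ is a sum of constant sheaves on the partial diagonals of codimension $b$; see~\cite{Totaro,Petersen}. On such a diagonal, at least $r_1-2b$ simple coordinates remain free. Each raises the cohomological degree by one, since $H^0(U,\chi)=0$. So the cohomology of $\boxtimes_i\chi^{m_i}$ on $\operatorname{Conf}_r(U)$ starts in degree at least $r_1/2$. Finally $n\geqslant2r-r_1$ gives $n-r+r_1/2\geqslant n/2$.
\end{proof}

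\begin{lemma}[Detection by characters]\label{lem:detect}
Let $C$ be $\Ga$ or $\Gm$, and let $\cK$ be a complex on $C$ with $H^b(i_y^!\cK)\ne0$ for some $y$. Then $H^{b'}(C,\cK\otimes\cL)\ne0$ for some $b'\leqslant b$ and some Artin--Schreier or Kummer sheaf $\cL$, respectively.
\end{lemma}
\begin{proof}
In our normalization, $\cK$ has a nonzero perverse cohomology sheaf $\cP$ in a degree at most $b-1$. A perverse sheaf on $C$ has cohomology only in degrees $0$ and $1$, so the perverse spectral sequence degenerates. It is therefore enough to find $\cL$ with $R\Gamma(C,\cP\otimes\cL)\ne0$.

On $\Ga$, the Fourier transform of the dual of $\cP$ is nonzero~\cite[Chapter~III]{KW}, and any nonzero stalk supplies $\cL$. On $\Gm$, take $\cL$ trivial if $\cP$ has nonzero Euler characteristic. Otherwise the Grothendieck--Ogg--Shafarevich formula shows that all composition factors of $\cP$ are Kummer sheaves, possibly of infinite order. Take $\cL$ inverse to one that is a subobject.
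\end{proof}

\begin{proposition}[Constant coefficients]\label{prop:base}
Suppose that $d\geqslant0$ and
\begin{equation}\label{eq:range}
 a\geqslant3d+3,\qquad n\geqslant7N+(7k+1)a.
\end{equation}
Then $H^d(Z(a),\E)$ has width at most $d+2N$.
\end{proposition}
\begin{proof}
Let $Z^0\subseteq Z_n(U)$ be the open set with at least $N$ simple roots. Reduction of $f$ gives a map from $Z^0$ to the group $G$ of units modulo $M$. It is smooth, because the classes $1/(T-z)$, for $N$ distinct simple roots $z$, span the residues modulo $M$.

Choose monic divisors $1=M_0\mid M_1\mid\cdots\mid M_N=M$ with $\deg M_i=i$. Let $Z^i\subseteq Z^0$ be defined by $f\equiv f_0\pmod{M_i}$, and let $G_i$ be the group of units modulo $M_i$. Then $Z^{i-1}$ maps smoothly to a coset of $C=\ker(G_i\to G_{i-1})$, and $Z^i$ is a fibre. If $C=\Gm$, it is a direct factor of $G_i$, so every Kummer sheaf on $C$ extends to a multiplicative rank-one sheaf on $G_i$. If $C=\Ga$, the same holds for Artin--Schreier sheaves: extend the character of points over a finite field and use the Lang isogeny.

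Let $\cL$ be a multiplicative rank-one sheaf on $G$, and suppose that an irreducible representation occurs in $H^e(Z^i,\cL)$. By smoothness, it occurs in degree $e+2$ in a $!$-stalk of the direct image of $\cL$ from $Z^{i-1}$ to the coset. Apply Lemma~\ref{lem:detect} to its isotypic part. We find that it occurs in $H^{e'}(Z^{i-1},\cL')$ for some $e'\leqslant e+2$ and another multiplicative sheaf $\cL'$ on $G$.

By Lemma~\ref{lem:codim} and (\ref{F1}), we have $H^d(Z(a),\E)=H^d(Z^N,\E)$. So each of its constituents occurs in some $H^e(Z^0,\cL)$ with $e\leqslant d+2N$. Since $n\geqslant3d+7N+3$, the same two results identify this group with $H^e(Z_n(U),\cL)$. Multiplicativity gives $\cL$ the form required in Lemma~\ref{lem:free}, and $e<n/2$. That lemma completes the proof.
\end{proof}

\section{Removal of multiple clusters}\label{sec:induction}

\begin{proposition}[Nearby cycles in a residue class]\label{prop:induction}
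For every family and every $d\geqslant0$ and $a$ satisfying \eqref{eq:range}, the group $H^d(Z(a),\cN)$ has width at most $2N+(4k+2)d$.
\end{proposition}
\begin{proof}
We use induction on $d$, for all families at once. Everything is restricted to $Z(a)$.

\smallskip
\emph{Step 1: a resolution.} For a chain $\sigma=(I_0\subsetneq\cdots\subsetneq I_r)$ of subsets of $[k]\times[n]$, let $\jmath_\sigma$ be the inclusion of $Z_{I_0}\cap\cdots\cap Z_{I_r}$. It is an affine open immersion, so
\[
 C^r:=\bigoplus_{\sigma=(I_0\subsetneq\cdots\subsetneq I_r)}\jmath_{\sigma*}\cN^{I_r}
\]
is perverse. Take the usual alternating coboundary. Its components are restriction maps, composed with $\cN^{I_r}\to\cN^{I_{r+1}}$ when a new last member is added. This gives a $\Gamma_n$-equivariant complex $C$ of perverse sheaves. Prefixing $\varnothing$ to a chain changes neither its open set nor its sheaf. This operation is a contracting homotopy for the augmented complex $\E\to C$, so $C$ resolves $\E$.

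Filter $C$ by the cardinality of $I_0$. The graded pieces are sums of complexes $C_I$, formed from the chains that start at $I$. Each $C_I$ is the direct image of its restriction to $Z_I$. When $I$ is the whole index set, $C_I=\cN$, and this is a quotient complex of $C$. Write $\mathcal H^i(C_I)$ for the cohomology of $C_I$ in the abelian category of perverse sheaves. The long exact sequence shows that every constituent of $H^d(Z(a),\cN)$ occurs either in $H^d(Z(a),\E)$ or in the representation induced from some
\begin{equation}\label{eq:term}
 H^{d+1-i}\bigl(Z(a)\cap Z_I,\ \mathcal H^i(C_I)\bigr),\qquad i\geqslant0,
\end{equation}
where the complement $J$ of $I$ has size $s\geqslant1$. Proposition~\ref{prop:base} handles the first alternative.

\smallskip
\emph{Step 2: simple clusters contribute nothing.} We claim that $C_I$ is acyclic on the open subset of $Z_I$ where a given $\pi\subseteq J$ is a simple cluster. There, every member of a chain with a nonzero term contains $\pi$ or is disjoint from it. Delete $\pi$ from all members and discard repetitions, obtaining a chain $K_0\subsetneq\cdots\subsetneq K_t$ with $K_0=I$. Filter by $t$.

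By \eqref{eq:simple}, all chains giving the same $K_0,\ldots,K_t$ have the same open set and the same sheaf. They are
\begin{align*}
 \sigma_u&=(K_0,\ldots,K_u,K_{u+1}\cup\pi,\ldots,K_t\cup\pi),\\
 \sigma_u'&=(K_0,\ldots,K_u,K_u\cup\pi,\ldots,K_t\cup\pi)
\end{align*}
for $0\leqslant u\leqslant t$. Among these chains, the faces of $\sigma_u'$ are $\sigma_u$ and, if $u>0$, $\sigma_{u-1}$. Each graded piece is thus a two-term complex whose differential is a triangular matrix with diagonal entries $\pm1$. This proves the claim.

Let $W\subseteq\wh Z$ be the closed set on which $F$ has no simple root. There $F$ has at most $s/2$ distinct roots, so $\codim W\geqslant s/2$. We have shown that $\mathcal H^i(C_I)$ is supported on $\rho^{-1}W$. This set misses $Z(a)$ if $s>a$. Otherwise its intersection with $Z(a)$ lies in the open set $\Omega$ of Lemma~\ref{lem:division}.

\smallskip
\emph{Step 3: division.} On $\wh Z$, form the complex $\wh C$ in the same way from the chains $\varnothing=J_0\subsetneq\cdots\subsetneq J_r\subseteq J$ and the sheaves $\wh\cN^{J_r}$. By Lemma~\ref{lem:remainder}, the functor $\cP\mapsto\rho^*\cP\otimes\cN^I$ is, locally on $\Omega$, an external product followed by a smooth pullback. It is therefore exact on perverse sheaves, and it commutes with direct images from open subsets of $\wh Z$. By the same lemma, the natural maps identify $C_I$ with $\rho^*\wh C\otimes\cN^I$ on $\Omega$. Hence
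\[
 \mathcal H^i(C_I)|_\Omega\cong\rho^*\mathcal H^i(\wh C)\otimes\cN^I.
\]
One component of the first differential of $\wh C$ is $\E\to\wh\cN^J$. It is injective by (\ref{F2}), so $\mathcal H^0(\wh C)=0$. We may therefore assume $i\geqslant1$ in \eqref{eq:term}.

Apply Lemma~\ref{lem:division} with $D=d+1-i\leqslant d$ and $c=s/2$. Each $\Gamma_{n-s}$-constituent of \eqref{eq:term} occurs in some $H^{d'}(Z'(a'),\cN')$, where
\[
 0\leqslant d'\leqslant d-s/2,\qquad n'=n-s,\qquad N'=N+ks,\qquad a'=a-s.
\]
These parameters again satisfy \eqref{eq:range}, and $d'<d$. By the inductive hypothesis, the representation induced from \eqref{eq:term} has width at most
\[
 s+2(N+ks)+(4k+2)(d-s/2)=2N+(4k+2)d.\qedhere
\]
\end{proof}

\section{Uniform bounds and the singular series}\label{sec:proof}

\subsection{Degeneration of the shifts}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Take the family with $U=\A^1$, $M=1$ and
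\[
 w_j=\lambda^nh_j(T/\lambda).
\]
These are polynomials divisible by $\lambda$, because $\deg h_j<n$. Scaling $x$ and $\lambda$ contracts $X$ to a point and identifies $X\setminus Z$ with $Y\times\Gm$. Put $\cK=\omega_{X\setminus Z}[-2\dim X]$. By duality, $H_c^{2n-d}(Y,\E)^\vee$ is a summand of $H^d(X\setminus Z,\cK)$.

Let $\jmath$ and $\imath$ be the inclusions of $X\setminus Z$ and $Z$. The cohomology of a $\Gm$-equivariant complex on a cone is its stalk at the vertex; see~\cite{Braden}. So $R\Gamma(X,\jmath_!\cK)=0$, and
\[
 H^d(X\setminus Z,\cK)=H^d(Z,\imath^*\jmath_*\cK).
\]
The complex $\imath^*\jmath_*\cK$ consists of the derived inertia invariants of $R\Psi\cK$. It therefore suffices to bound the width of $H^e(Z,R\Psi\cK)$ for $e\leqslant d$.

Put $a=3d+3$, so that $n\geqslant(7k+1)a$. Let $Z^*$ be the open set on which $f$ has at least $n-a$ nonzero simple roots. It contains $Z(a-1)$, so its complement has codimension at least $d+1$ by Lemma~\ref{lem:codim}. As $R\Psi\cK$ is perverse, $H^e(Z,R\Psi\cK)$ injects into $H^e(Z^*,R\Psi\cK)$. Stratify $Z^*$ by the set $J$ of indices whose coordinate is zero. Let $s\leqslant a$ be its size and $I$ its complement.

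At a point $x$ of this stratum, apply Lemma~\ref{lem:remainder} with $J_1=J$ and with $J_2$ the union of the nonzero multiple clusters. We claim that, near $\rho_2(x)$, the model $\wh X_2$ is smooth over $\A^1$ wherever $\lambda\ne0$. Near a point with $T\ne0$ and $\lambda=0$, each difference $w_j-w_{j'}$ with $j\ne j'$ is a power of $\lambda$ times a unit. This is where we use that the shifts are distinct. Thus the local factors $Q_1,\ldots,Q_k$ of the $FV+w_j$ are pairwise coprime for $\lambda\ne0$. As $F$ and $V$ are coprime, the variations $V\,\delta F+F\,\delta V$ include all polynomials of degree less than $ks_2$. By the Chinese remainder theorem, $(F,V)\mapsto(Q_1,\ldots,Q_k)$ is smooth there. Its base change from $\wh X_2$ to the space of ordered roots is then smooth as well, which proves the claim.

Consequently $X\to\wh X_1$ is smooth at the points with $\lambda\ne0$ near $x$. At those points $\cK$ is canonically the pullback of $\omega_{\wh X_1}[-2\dim\wh X_1]$. Let $\cP$ be the nearby cycles of the latter complex; it is perverse on $\wh Z_1$. By (\ref{F2}) and Lemma~\ref{lem:remainder}, cup product gives
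\[
 R\Psi\cK\cong\rho^*\cP\otimes\cN^I
\]
on a neighbourhood of the stratum.

For $s=0$, the stratum is open and equals $Z'(a)$ for the family with $U'=\Gm$ and $M'=1$. Proposition~\ref{prop:induction} bounds the width of its contribution by $(4k+2)d$. For $s\geqslant1$, the stratum is $\Omega\cap\rho^{-1}W$, where $W=\{x_J=0\}$ has codimension $s$. Lemma~\ref{lem:division} leads to families with
\[
 d'\leqslant d-s,\qquad n'=n-s,\qquad N'=ks,\qquad a'=a-s.
\]
These satisfy \eqref{eq:range}. By Proposition~\ref{prop:induction}, the contribution has width at most
$s+2ks+(4k+2)(d-s)\leqslant(4k+2)d$.
\end{proof}

\subsection{The main term}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hypothesis on $q$ gives $5^{9kn}\leqslant q^{n/(48k^2)}$. By Proposition~\ref{prop:long},
\begin{equation}\label{eq:long}
 |S(\mathbf i)|\leqslant3q^{1/2}q^{n-n/(48k^2)}\qquad\text{if }\max_j i_j>n/k.
\end{equation}
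The case $\mathbf i=(n,\ldots,n)$ is part~(\ref{it:chowla}).

For part~(\ref{it:primes}), the identity $\Lambda(g)=-\sum_{a\mid g}\mu(a)\deg a$ gives
\begin{equation}\label{eq:expand}
 \sum_{f\in\mathcal M_n}\prod_j\Lambda(f+h_j)=(-1)^k\sum_{\mathbf i}i_1\cdots i_k\,S(\mathbf i).
\end{equation}
By \eqref{eq:long}, the terms with $\max_j i_j>n/k$ are absorbed by the error term. In the other terms $\sum_j i_j\leqslant n$, so $S(\mathbf i)=q^nc(\mathbf i)$, where
\[
 c(\mathbf i):=\sum\frac{\mu(a_1)\cdots\mu(a_k)}{|\operatorname{lcm}(a_1,\ldots,a_k)|}.
\]
This sum runs over those $a_j\in\mathcal M_{i_j}$ for which the congruences $f\equiv-h_j\pmod{a_j}$ are compatible. It defines $c(\mathbf i)$ for all nonnegative $\mathbf i$, and
\[
 \sum_{\mathbf i}c(\mathbf i)u^{\mathbf i}=\prod_PE_P(u),\qquad
 E_P(u)=1+\frac1{|P|}\sum_B\Bigl(\prod_{j\in B}(1-u_j^{\deg P})-1\Bigr).
\]
Here $B$ runs over the $\nu(P)$ classes of indices with congruent shifts modulo $P$. Since $\prod_P(1-u^{\deg P}/|P|)=1-u$, the series equals $G(u)\prod_j(1-u_j)$, where
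\[
 G(u)=\prod_P\Bigl(E_P(u)\prod_j\bigl(1-u_j^{\deg P}/|P|\bigr)^{-1}\Bigr),\qquad G(1,\ldots,1)=\mathfrak S.
\]

Put $\Delta=\prod_{j<j'}(h_j-h_{j'})$, which has degree at most $k^2n$. On the polydisc $|u_j|\leqslant q^{1/(2k)}$, the factor of $G$ at $P$ is $1+O(|P|^{-3/2})$ if $P\nmid\Delta$, and $1+O(|P|^{-1/2})$ otherwise. Splitting at $|P|=n$ shows that $\sum_{P\mid\Delta}|P|^{-1/2}=O(\sqrt n)$. Cauchy's estimate now gives
\[
 |c(\mathbf i)|\leqslant e^{O(\sqrt n)}q^{-(i_1+\cdots+i_k)/(2k)}.
\]
Extending the sum of $i_1\cdots i_k\,c(\mathbf i)$ from $\max_j i_j\leqslant n/k$ to all $\mathbf i$ thus costs at most $e^{O(\sqrt n)}q^{-n/(2k^2)}$. The complete sum is the derivative $\partial_{u_1}\cdots\partial_{u_k}$ of $G(u)\prod_j(1-u_j)$ at $(1,\ldots,1)$, which is $(-1)^k\mathfrak S$. Substituting in \eqref{eq:expand} proves the first formula.

There are $O(q^{n/2})$ proper prime powers of degree $n$, and $\Lambda$ equals $n$ on the irreducibles in $\mathcal M_n$. The formula for the number of prime tuples follows.
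\end{proof}

\section{Consequences and limitations}\label{sec:conclusion}

Since $q>k$, the singular series is at least the positive constant $\prod_P(1-k/|P|)(1-1/|P|)^{-k}$. The uniformity in Theorem~\ref{thm:main} therefore gives the following statement.

\begin{corollary}[Existence in every large degree]
Let $k\geqslant2$ and $q\geqslant5^{432k^3}$. There is an $n_0(k,q)$ such that, for every $n\geqslant n_0$ and all distinct $h_1,\ldots,h_k$ of degree less than $n$, some $f\in\mathcal M_n$ makes all $f+h_j$ irreducible. In particular, for every prime $p\geqslant5^{3456}$, each nonzero polynomial in $\F_p[T]$ is a difference of two monic irreducibles in infinitely many ways.
\end{corollary}

Theorem~\ref{thm:width} needs no lower bound on $q$. That bound enters only when the Betti numbers in Proposition~\ref{prop:long} are compared with the saving from Deligne's theorem, and we have not tried to optimize it. The conjectures over small fields, and over one fixed field for all $k$ simultaneously, are not settled here. Nor do we treat shifts of degree at least $n$, nonlinear polynomials in $f$, or the integers. No step of the proof relies on computation.

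\end{document}
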